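# A quantitative Kesten theorem for linear groups and hyperbolic groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** For a probability measure $\mu$ on a discrete group, let $\beta(\mu)$ be the supremum of the $\mu$-masses of cosets of amenable subgroups. We prove that $\beta(\mu)\le\|\lambda(\mu)\|\le\beta(\mu)^c$ on $\mathrm{GL}_d(K)$ for every field $K$, with $c>0$ depending only on $d$. We prove the same on every hyperbolic group. This solves the one percent problem of Becker and Breuillard and proves the conjectures of Breuillard and Jacobé de Naurois, with a polynomial modulus.

## 1. Introduction

All groups are regarded as discrete, and all measures have countable support. Let $\lambda$ be the left regular representation of a group $\Gamma$. For a probability measure $\mu$ on $\Gamma$ put
$$\beta(\mu)=\sup\{\mu(gA):\ g\in\Gamma,\ A\le\Gamma\text{ amenable}\}.$$
For symmetric $\mu$, Kesten's theorem says that $\|\lambda(\mu)\|=1$ exactly when the support generates an amenable group. In general $\beta(\mu)\le\|\lambda(\mu)\|$ [BJ, Proposition 1]. The group has the *one percent property* if a converse holds: $\|\lambda(\mu)\|>\varepsilon$ implies $\beta(\mu)\ge\delta(\varepsilon)>0$.

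### Previous results

For linear groups, Becker and Breuillard [BB] treated the "ninety-nine percent" regime: if $\|\lambda(\mu)\|$ is close to $1$, then so is $\beta(\mu)$. They asked whether $\mathrm{GL}_d(K)$ has the one percent property uniformly in the field $K$ [BB, §1.5.9].

Breuillard and Jacobé de Naurois [BJ] proved the property for free and fully residually free groups, settling a question first studied in Sert's thesis. Their modulus is $\delta(\varepsilon)=\exp(-C\varepsilon^{-14})$. They conjectured the property for hyperbolic groups, for finitely generated linear groups, and for $\mathrm{GL}_d(\mathbb C)$. They also suggested that free groups might have a polynomial modulus. Their proof uses Ozawa's theorem that free groups are uniformly exact. The analogue of that theorem for linear and torsion-free hyperbolic groups is left open in [Oz].

### New results

**Theorem A.** *For every $d$ there is $c=c(d)>0$ such that, for every field $K$, every subgroup $\Gamma\le \mathrm{GL}_d(K)$ and every probability measure $\mu$ on $\Gamma$,*
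$$\beta(\mu)\le\|\lambda(\mu)\|\le\beta(\mu)^{c}.$$

**Theorem B.** *The same inequalities hold on every word-hyperbolic group $\Gamma$, with $c=c(\Gamma)>0$.*

Thus $\log\|\lambda(\mu)\|$ is determined up to a constant factor by the masses of amenable cosets. The polynomial bound is new even for free groups. It is optimal apart from the value of $c$: the uniform measure on $s\ge2$ free generators has $\beta=2/s$ and norm $2\sqrt{s-1}/s$.

The method also applies to quasi-regular representations. Write $\pi_X$ for the permutation representation on $\ell^2(X)$.

**Theorem C.** *Let $G$ be a nontrivial connected semisimple complex algebraic group. Put $\beta_{\rm alg}(\mu)=\sup_{g,H}\mu(gH)$, where $H$ ranges over proper algebraic subgroups. There is $c=c(\dim G)>0$ such that every probability measure $\mu$ on $G$ satisfies*
$$\beta_{\rm alg}(\mu)\le\sup_H\|\pi_{G/H}(\mu)\|\le\beta_{\rm alg}(\mu)^c .$$

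The previous upper bound, $1-c(1-\beta_{\rm alg}(\mu))$ [BB, Corollary 1.2], does not tend to $0$ with $\beta_{\rm alg}(\mu)$.

**Corollary D.** *Let $\Gamma$ and $c$ be as in Theorem A or B. Suppose a nonempty finite set $S\subset\Gamma$ has at most $M$ elements in each coset of an amenable subgroup. Then*
$$|SB|\ge(|S|/M)^{2c}\,|B|\qquad\text{for every finite }B\subset\Gamma .$$
*In particular $|S^n|\ge(|S|/M)^{2cn}$ for all $n$.*

Indeed, if $u_S$ is the uniform measure on $S$, then $|B|=\langle\lambda(u_S)1_B,1_{SB}\rangle\le\|\lambda(u_S)\|\,|B|^{1/2}|SB|^{1/2}$. The product theorems of [BGT, PS] give finer structural information about sets of small tripling, and [DS] treats $|S^n|$ in hyperbolic groups. The new feature here is that $B$ is arbitrary, however large compared with $S$.

### Method

We do not use uniform exactness. Given a set $S$ with large norm, an extremal choice produces a subset $T$ of polynomial density with a strong regularity property. Dudley's chaining argument [Du] makes this regularity uniform over any class of sets of bounded VC dimension (§2). The same $T$ therefore works at every place of the field. At each place we prove a quantitative form of Furstenberg's lemma on invariant measures on projective space (§3). The product formula then shows that $T$ has small height, which contradicts Breuillard's height gap theorem [Br] (§4).

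The strategy of summing local estimates into a height comes from [Br, BB]. In §5 we use the level set of a matrix coefficient as in [BJ]. Hyperbolic groups are treated in §6.

## 2. Regular families

Let a group act on a set $X$. If $X\to X'$ is equivariant, then
$$\|\pi_X(\mu)\|\le\|\pi_{X'}(\mu)\|. \tag{1}$$
To see this, replace functions on $X$ by their $\ell^2$-norms on the fibres and apply Cauchy–Schwarz.

A *family* is a nonempty finite multiset of group elements. For a family $T$, we write $u_T$ for its uniform measure. The symbols $\mathbb E$ and $\Pr$ refer to a uniformly random $g\in T$.

**Definition.** Let $0<\theta\le1/2$. A family $T$ is *$\theta$-regular on $X$* if there are finitely supported nonnegative measures $\nu_g$ on $X$, for $g\in T$, with the following property. Put
$$\nu_g'=g\nu_g,\qquad \nu=\mathbb E\,\nu_g,\qquad \nu'=\mathbb E\,\nu_g' .$$
Then $\nu$ and $\nu'$ are probability measures, and for every subfamily $E\subset T$,
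$$\Big\|\mathbb E\Big[1_E\frac{d\nu_g}{d\nu}\Big]\Big\|_{L^2(\nu)}\le\Pr(E)^{1-\theta},\qquad
\Big\|\mathbb E\Big[1_E\frac{d\nu'_g}{d\nu'}\Big]\Big\|_{L^2(\nu')}\le\Pr(E)^{1-\theta}.$$

**Lemma 2.1.** *If $\|\pi_X(u_S)\|>\varepsilon>0$, then $S$ has a $\theta$-regular subfamily $T$ with $|T|\ge\varepsilon^{1/\theta}|S|$.*

*Proof.* Let $W_E$ be the compression of $\pi_X(u_E)$ to $\ell^2(X_0)$, where $X_0\subset X$ is finite and large enough that $\|W_S\|>\varepsilon$. Choose a nonempty $T\subset S$ maximizing $|T|^\theta\|W_T\|$, and put $\rho=\|W_T\|\le1$. Then $|T|^\theta\ge\varepsilon|S|^\theta$. Also $\|W_E\|\le\rho\Pr(E)^{-\theta}$ for every nonempty $E\subset T$.

The matrix $W_T$ is nonnegative, so there are nonnegative unit vectors $\xi,\zeta\in\ell^2(X_0)$ with $W_T\xi=\rho\zeta$ and $W_T^*\zeta=\rho\xi$. Set
$$\nu_g(x)=\rho^{-1}\xi(x)\zeta(gx).$$
Then $\nu=\xi^2$ and $\nu'=\zeta^2$. The two densities in the definition are $\Pr(E)\rho^{-1}(W_E^*\zeta)/\xi$ and $\Pr(E)\rho^{-1}(W_E\xi)/\zeta$. Both have norm at most $\Pr(E)\|W_E\|/\rho$. ∎

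**Lemma 2.2.** *Let $T$ be $\theta$-regular, $E\subset T$ and $B\subset X$. The following hold, as do their primed versions.*

1. $\mathbb E[1_E\,\nu_g(B)]\le\Pr(E)^{1-\theta}\nu(B)^{1/2}$.
2. $\nu_g(X)\ge1/2$ *for every* $g\in T$.
3. $\Pr\big(\nu_g(B)\ge\nu(B)/2\big)\ge\nu(B)/4$.
4. $\mathbb E|\nu_g(B)-\nu(B)|\le3\sqrt\theta$.

*Proof.* Part 1 is Cauchy–Schwarz. Apply it with $E=T\setminus\{g\}$ and $B=X$, and write $n=|T|$. This gives
$$1-\nu_g(X)/n\le(1-1/n)^{1-\theta}\le1-(1-\theta)/n,$$
which proves part 2. If $E$ is the event in part 3, then $\nu(B)/2\le\mathbb E[1_E\nu_g(B)]\le\Pr(E)^{1/2}\nu(B)^{1/2}$, which proves part 3.

For part 4, let $E=\{g:\nu_g(B)>\nu(B)\}$, $p=\Pr(E)$ and $f=\mathbb E[1_E\,d\nu_g/d\nu]$. Regularity for $E$ and for its complement gives
$$\|f-p\|_2^2=(1-p)\|f\|_2^2+p\|1-f\|_2^2-p(1-p)\le p(1-p)\big(p^{1-2\theta}+(1-p)^{1-2\theta}-1\big).$$
This is at most $2\theta$, because $u(u^{1-2\theta}-u)\le2\theta u\log(1/u)\le\theta$ for $0<u\le1$. Finally, $\mathbb E|\nu_g(B)-\nu(B)|=2\int_B(f-p)\,d\nu\le2\sqrt{2\theta}$. ∎

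Let $\mathcal B$ be a class of subsets of $X$ containing $\emptyset$. We say it has *complexity at most $\chi$* if it has at most $(m+1)^\chi$ traces on every $m$-point set. Put
$$\operatorname{disc}(\sigma,\sigma')=\sup_{B\in\mathcal B}|\sigma(B)-\sigma'(B)|.$$
If $\mathcal B$ is invariant under the group, this is an invariant pseudometric on measures.

**Lemma 2.3.** *There is an absolute constant $C_0\ge1$ with the following property. Let $\mathcal B$ be invariant and of complexity at most $\chi$, and let $\omega>0$. Let $T$ be $\theta$-regular, with $\theta$ small enough in terms of $\chi$ and $\omega$. Then:*

*(a) There are numbers $M_g\ge0$ such that, for all $E\subset T$, $g\in T$ and $B\in\mathcal B$,*
$$\mathbb E[1_EM_g]\le C_0\Pr(E)^{1-\theta},\qquad \nu_g(B)\le M_g\,\nu(B)^{1/4},\qquad\nu_g'(B)\le M_g\,\nu'(B)^{1/4}.$$

*(b) $\mathbb E\operatorname{disc}(g\nu,\nu')\le\omega$.*

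*Proof.* For $i\ge0$, let $\mathcal B_i\ni\emptyset$ be a maximal subclass whose members are at mutual distance $\nu(B\triangle B')>2^{-i}$. With positive probability, $m=\lceil2^{i+1}\log|\mathcal B_i|\rceil$ independent $\nu$-random points distinguish all its members. So $|\mathcal B_i|\le(m+1)^\chi$, which gives $|\mathcal B_i|\le2^{\chi'(i+1)}$ with $\chi'$ depending only on $\chi$.

Let $\mathcal D_i$ consist of the sets $B\triangle B'$ of $\nu$-measure at most $2^{1-i}$, with $B\in\mathcal B_i$ and $B'\in\mathcal B_{i+1}$. Put $Z_i(g)=\max_{B\in\mathcal D_i}\nu_g(B)$. Partition $E$ according to a set attaining this maximum. If $3\chi'\theta\le1/8$, then Lemma 2.2(1) and Hölder's inequality give
$$\mathbb E[1_EZ_i]\le|\mathcal D_i|^\theta\Pr(E)^{1-\theta}2^{(1-i)/2}\le2\cdot2^{-3i/8}\Pr(E)^{1-\theta}. \tag{2}$$

Given $B\in\mathcal B$, choose $B_i\in\mathcal B_i$ within distance $2^{-i}$ of $B$. For large $i$, the sets $B_i$ and $B$ agree on the finite support of $\nu$, which contains the support of $\nu_g$. Hence
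$$\nu_g(B\triangle B_j)\le\sum_{i\ge j}Z_i(g). \tag{3}$$
If $2^{-j-1}<\nu(B)\le2^{-j}$, we may take $B_j=\emptyset$. Therefore $\nu_g(B)\le\big(2\sum_i2^{i/4}Z_i(g)\big)\nu(B)^{1/4}$. Let $M_g$ be the sum of this coefficient and its primed analogue. Then (2) proves (a).

By (2), (3) and Lemma 2.2(4),
$$\mathbb E\operatorname{disc}(\nu_g,\nu)\le3\sqrt\theta\,|\mathcal B_j|+2^{-j}+2\sum_{i\ge j}2^{-3i/8}.$$
Choosing $j$ large and then $\theta$ small makes this at most $\omega/2$. The same holds for the primed measures. Now (b) follows from $\operatorname{disc}(g\nu,\nu')\le\operatorname{disc}(\nu,\nu_g)+\operatorname{disc}(\nu_g',\nu')$. ∎

To bound complexities we use the standard fact that $q$ affine functions on $\mathbb R^p$ have at most $(2q+1)^p$ sign patterns.

## 3. The estimate at one place

Fix $d\ge2$ and put $D=d^2$. In §§3–4, the letters $C,c$ denote positive constants that depend only on $d$ and may change from line to line.

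A finite subset of $\mathrm{SL}_d$ is *in general position* if any $D$ distinct elements of it are linearly independent as matrices. Let $\Delta(g_1,\dots,g_D)$ be the $D\times D$ determinant whose columns list the entries of the $g_i$. It is unchanged by $g_i\mapsto ag_ib$ for $a,b\in\mathrm{SL}_d$.

In this section $k$ is one of the following:

- $\mathbb C$ with its usual absolute value, in which case we set $\iota=1$;
- a complete algebraically closed field with a nontrivial non-archimedean absolute value, in which case we set $\iota=0$.

When $\iota=0$, all norms are required to be ultrametric. The symbol $\|\cdot\|$ denotes the Euclidean norm if $\iota=1$ and the sup norm if $\iota=0$. It also denotes the associated norms on operators and exterior powers.

For norms $N,N'$ on $k^d$, put
$$\ell_{N,N'}(g)=\log\big(\|g\|_{N\to N'}\,\|g^{-1}\|_{N'\to N}\big)\ge0,\qquad \ell(g)=\log(\|g\|\,\|g^{-1}\|).$$
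An element of $\mathrm{SL}_d(k)$ has an eigenvalue of absolute value at least $1$. Hence
$$0\le\log\|g\|_{N\to N}\le\ell_{N,N}(g)\qquad(g\in \mathrm{SL}_d(k)). \tag{4}$$
For $T\subset\mathrm{SL}_d(k)$ in general position with $|T|\ge D$, define
$$\Lambda=\inf_{N,N'}\mathbb E\,\ell_{N,N'}(g),\qquad J=\mathbb E\log|\Delta(g_1,\dots,g_D)|.$$
Here $(g_1,\dots,g_D)$ is a uniformly random tuple of distinct elements of $T$.

**Proposition 3.1.** *There is $C_1=C_1(d)$ with the following property. For every $\eta>0$ there are $\theta$ and $n_0$, depending only on $d$ and $\eta$, such that if $T\subset\mathrm{SL}_d(k)$ is in general position, is $\theta$-regular on $X=\mathbb P^{d-1}(k)$, and has $|T|\ge n_0$, then*
$$\Lambda\le\eta\big((D+1)\Lambda-J+C_1\iota\big).$$

### The test sets

Let $\mathcal B$ consist of the sets $\{[x]\in X:\|Lx\|<u\|L'x\|\}$, where $u\ge0$ and $L,L'$ are linear maps from $k^d$ to arbitrary coordinate spaces. This class is $\mathrm{GL}_d(k)$-invariant.

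**Lemma 3.2.** *The complexity of $\mathcal B$ is bounded in terms of $d$ alone.*

*Proof.* If $\iota=1$, membership of a given point is decided by the sign of a linear function on the real $D$-dimensional space of Hermitian forms. The sign pattern bound applies.

Let $\iota=0$, and fix nonzero vectors $x_1,\dots,x_m$. Adding a basis, we may assume that they span $k^d$. Replace each of the two seminorms defining our set by its maximum with $\epsilon\|\cdot\|$. For small $\epsilon$ this does not change the trace. So it suffices to count the traces of the sets $\{N<N'\}$, where $N,N'$ are ultrametric norms.

Choose a $d$-element index set $I$ maximizing $|\det(x_i)_{i\in I}|/\prod_{i\in I}N(x_i)$, and write $x_j=\sum_{i\in I}c_{ij}x_i$. Cramer's rule gives $|c_{ij}|N(x_i)\le N(x_j)$. Therefore
$$N(x_j)=\max_{i\in I}|c_{ij}|N(x_i).$$
Choose $I'$ in the same way for $N'$. There are at most $m^{2d}$ pairs $(I,I')$. Given this pair, the trace is determined by the signs of at most $md^2$ affine functions of the $2d$ real numbers $\log N(x_i)$, $i\in I$, and $\log N'(x_i)$, $i\in I'$. ∎

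A *$t$-slab* is a set $\{[x]:|f(x)|<e^{-t}\|x\|\}$, where $f$ is a linear form of norm $1$. Slabs belong to $\mathcal B$. The image of a $t$-slab under $g$ lies in a $(t-\ell(g))$-slab. Moreover:
$$\text{if }\ell(g)>2t,\text{ then }X=U\cup g^{-1}U'\text{ for some }t\text{-slabs }U,U'. \tag{5}$$
Indeed, after multiplying on both sides by isometries, we may assume $g=\operatorname{diag}(a_1,\dots,a_d)$ with $|a_1|\ge\dots\ge|a_d|$. Then $|x_1|\,|(gx)_d|\le e^{-\ell(g)}\|x\|\,\|gx\|$, which gives (5).

### Proof of Proposition 3.1

Write $n=|T|$. Define
$$Y=\sum_{i=1}^D\ell(g_i)+\iota\log D!-\log|\Delta(g_1,\dots,g_D)|,\qquad Q=\mathbb E\,\ell+\mathbb E\,Y+\iota .$$
Expanding the determinant and using (4) shows that $Y\ge0$. Steps 1–3 will prove
$$\Lambda\le\eta Q. \tag{6}$$
This is trivial if $Q=0$, so assume $Q>0$. Take $\theta$ small enough for Lemma 2.3 to apply. The constants below do not depend on $\theta$ or $\eta$.

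Let $\phi(t)$ be the supremum of $\max(\nu(U),\nu'(U))$ over all $t$-slabs $U$.

**Step 1: a heavy slab forces small determinants.** We claim that for some $A=A(d)\ge1$,
$$\phi(t)^A\le C\,(Q/t+1/n)\qquad\text{for all }t>0. \tag{7}$$
Let $U$ be a $t$-slab, and let $\alpha>0$ be either $\nu(U)$ or $\nu'(U)$. We may assume that $t\ge4d\iota$ and $2Q/t\le\alpha/16$, since otherwise $\alpha\le CQ/t$. Put $s=t/(4d)$.

By Lemma 2.2(3), with probability at least $\alpha/4$ the measure $\nu_g'$ gives mass at least $\alpha/2$ to $gU$ or to $U$, respectively. Discard the elements with $\ell(g)>t/2$ and those with $M_g>16C_0/\alpha$. By Markov's inequality, a set $E_0$ with $\Pr(E_0)\ge\alpha/8$ remains.

Fix $g\in E_0$. Then $\nu_g'$ gives mass at least $\alpha/2$ to some $(t/2)$-slab. Let $\sigma$ be the normalized restriction of $\nu'_g$ to that slab, and put $\kappa=32C_0/\alpha^2$. Since $\nu_g'(B)=\nu_g(g^{-1}B)$, Lemma 2.3(a) gives
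$$\sigma(B)\le\kappa\,\nu'(B)^{1/4},\qquad\sigma(B)\le\kappa\,(g\nu)(B)^{1/4}\qquad(B\in\mathcal B). \tag{8}$$
For $2\le j\le d$ define
$$\Sigma_j=\big\{(y_1,\dots,y_j)\in X^j:\ \|y_1\wedge\dots\wedge y_j\|<e^{-s}\|y_1\wedge\dots\wedge y_{j-1}\|\,\|y_j\|\big\}.$$
Any $d$ unit vectors in a $(t/2)$-slab have $|\det|\le d^\iota e^{-t/2}\le e^{-ds}$. So some initial segment of them lies in the corresponding $\Sigma_j$. Hence $\sigma^{\otimes j}(\Sigma_j)\ge1/d$ for some $j$.

Every one-variable section of $\Sigma_j$ belongs to $\mathcal B$. We may therefore use (8) and Jensen's inequality to replace the factors $\sigma$ one at a time. We replace the first $j-1$ by $\nu'$ and the last by $g\nu$. Each replacement changes the mass $p$ of $\Sigma_j$ to at least $(p/\kappa)^4$. Thus
$$\big(\nu'^{\otimes(j-1)}\otimes g\nu\big)(\Sigma_j)\ge c\,\alpha^C .$$
Now average over $g\in E_0$. We obtain one value of $j$ and fixed unit vectors $y_1,\dots,y_{j-1},x$ such that
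$$E=\{g\in T:(y_1,\dots,y_{j-1},gx)\in\Sigma_j\}$$
has $\Pr(E)\ge c\,\alpha^C$.

Since $E$ is nonempty, the $y_i$ are linearly independent. For $g\in E$, the distance from $gx$ to their span is less than $e^{-s}\|gx\|$. So a linear form $f$ of norm $1$ that vanishes on this span satisfies
$$|f(gx)|\le e^{-s}\|g\|\qquad(g\in E).$$
After multiplying on both sides by fixed isometries, $f(gx)$ becomes a fixed matrix entry. Expanding $\Delta$ then shows that $Y\ge s$ whenever $g_1,\dots,g_D\in E$.

If $|E|<D$, then $\Pr(E)<D/n$. Otherwise $(\Pr(E)/D)^D\le\Pr(Y\ge s)\le Q/s$. In both cases (7) follows.

**Step 2: a tail bound.** Assume $4A\theta\le1/2$. Let $\tau=\Pr(\ell(g)>2t)$, and suppose $\tau>0$. If $\ell(g)>2t$, then Lemma 2.2(2), (5) and Lemma 2.3(a) give
$$\tfrac12\le\nu_g(U)+\nu_g'(U')\le2M_g\,\phi(t)^{1/4}.$$
Averaging over these $g$ gives $\tau\le4C_0\tau^{1-\theta}\phi(t)^{1/4}$. By (7),
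$$\tau^{1/2}\le\tau^{4A\theta}\le C(Q/t+1/n).$$
Since $\tau\ge1/n$, the term $C/n$ is at most $\tau^{1/2}/2$ once $n_0$ is large. We conclude that $\Pr(\ell>t)\le(CQ/t)^2$ for all $t>0$. Integrating,
$$\mathbb E[1_E\,\ell]\le CQ\Pr(E)^{1/2}\qquad\text{for all }E\subset T. \tag{9}$$

**Step 3: an almost invariant norm.** By (7), there is $C_2=C_2(d)$ such that $R=C_2Q$ satisfies $\phi(R)\le1/4$, provided $n_0$ is large. Let $r\ge2$ be an integer, and put
$$T_0=\{g\in T:\operatorname{disc}(g\nu,\nu')\le1/(8r)\},\qquad F=T_0^{-1}T_0 .$$
By Lemma 2.3(b), $\Pr(T\setminus T_0)\le r^{-2}$ if $\theta$ is small in terms of $d$ and $r$.

Every $h\in F^r$ satisfies $\operatorname{disc}(h\nu,\nu)\le1/4$. If $\ell(h)>2R$, then (5) would give $1\le\nu(U)+(h\nu)(U')\le3/4$. Therefore $\|h\|\le e^{2R}$ for all $h\in F^r$. Following Rota and Strang [RS], set
$$N(x)=\max_{0\le j<r}\ \max_{h\in F^j}\ e^{-2Rj/r}\|hx\| .$$
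Then $\|x\|\le N(x)\le e^{2R}\|x\|$, and $N(hx)\le e^{2R/r}N(x)$ for $h\in F$.

By Markov's inequality there is $g_0\in T_0$ with $\ell(g_0)\le2Q$. Put $N'(y)=N(g_0^{-1}y)$. For $g\in T_0$ we have $\ell_{N,N'}(g)\le4R/r$. For every $g$ we have $\ell_{N,N'}(g)\le\ell(g)+2Q+4R$. By (9),
$$\Lambda\le\frac{4R}{r}+\frac{CQ}{r}+\frac{2Q+4R}{r^2}\le\frac{CQ}{r}.$$
Choosing $r\ge C/\eta$ proves (6).

**Step 4: change of coordinates.** For $a,b\in\mathrm{SL}_d(k)$, the set $aTb$ is in general position and is $\theta$-regular, with measures $b^{-1}\nu_g$. It has the same $\Lambda$ and $J$ as $T$. Applying (6) to it gives
$$\Lambda\le\eta\big((D+1)\,\mathbb E\,\ell(agb)-J+\iota(1+\log D!)\big).$$
It remains to show that $\inf_{a,b}\mathbb E\,\ell(agb)\le\Lambda+2\iota\log d$.

Given a norm $N$, choose a basis in its unit ball whose determinant is maximal in absolute value up to a factor $1+\epsilon$. The value group of $k$ is dense. So Cramer's rule shows that, in the coordinates of this basis,
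$$(1+\epsilon)^{-1}d^{-\iota/2}\|x\|\le N(x)\le d^{\iota/2}\|x\|.$$
Apply this to both $N$ and $N'$. Scalars do not affect $\ell$, so the two changes of basis can be rescaled into $\mathrm{SL}_d(k)$. This gives the required inequality. ∎

## 4. The global argument

In this section $K$ is algebraically closed and $\pi=\pi_{\mathbb P^{d-1}(K)}$.

For a place $v$ of a number field $K_0$, let $|\cdot|_v$ extend the standard absolute value on $\mathbb Q$, and put $w_v=[K_{0,v}:\mathbb Q_v]/[K_0:\mathbb Q]$. The *normalized height* of a finite set $F\subset\mathrm{GL}_d(K_0)$ is
$$\hat h(F)=\sum_vw_v\lim_{m\to\infty}\frac1m\log^+\max_{h\in F^m}\|h\|_v .$$
The limit at $v$ is at most $\log^+\max_{h\in F}\|h\|_{N\to N}$ for any norm $N$ at $v$.

**Height gap theorem** (Breuillard [Br]). *There is $\epsilon_d>0$ such that every finite $F\subset\mathrm{GL}_d(\overline{\mathbb Q})$ with $\hat h(F)\le\epsilon_d$ generates a virtually solvable group.*

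**Theorem 4.1.** *Let $S\subset\mathrm{SL}_d(K)$ be a nonempty finite set in general position. If $\operatorname{char}K>0$, assume also that no $D+1$ of its elements lie in a coset of a finite subgroup. Then $\|\pi(u_S)\|\le C|S|^{-\theta}$, where $C$ and $\theta>0$ depend only on $d$.*

*Proof.* Let $\eta\le1/(2D+2)$ be a constant depending only on $d$, to be fixed below. Take $\theta$ from Proposition 3.1. By Lemma 2.1, it suffices to bound the size of a $\theta$-regular subset $T\subset S$ in terms of $d$. We suppose that $T$ is large and derive a contradiction.

*Characteristic zero.* We first specialize to a number field. Choose homogeneous coordinates for the points in the supports of $\nu$ and $\nu'$. Take the $\mathbb Q$-algebra generated by these coordinates and by the entries of the elements of $T$. Invert all nonzero coordinates, all nonzero $2\times2$ minors of pairs of points, and all determinants $\Delta$ of $D$ distinct elements of $T$.

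The resulting algebra is finitely generated, so it has a homomorphism to $\overline{\mathbb Q}$. This homomorphism keeps distinct points distinct, preserves all relations $gx=y$, and preserves general position. It therefore preserves regularity. So we may assume that everything is defined over a number field $K_0$.

Apply Proposition 3.1 at each place $v$, with $k=\mathbb C$ or $\mathbb C_p$. We have $\Lambda_v=J_v=0$ for almost all $v$. The product formula gives $\sum w_vJ_v=0$, and $\sum w_v\iota_v=1$. Summing the local inequalities gives
$$\sum_vw_v\Lambda_v\le2C_1\eta .$$
Choose norms $N_v,N_v'$, standard at almost all places, such that $\psi(g)=\sum_vw_v\ell_{N_v,N_v'}(g)$ has mean at most $3C_1\eta$. At least half of $T$ satisfies $\psi\le6C_1\eta$. Let $E$ consist of $q$ such elements, where $q=q(d)$ is specified below, and let $F=E^{-1}E$. By (4),
$$\log\|g^{-1}g'\|_{N_v\to N_v}\le\ell_{N_v,N_v'}(g)+\ell_{N_v,N_v'}(g').$$
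Hence $\hat h(F)\le2\sum_{g\in E}\psi(g)\le12qC_1\eta$. Fix $\eta$ so that this is at most $\epsilon_d$. Then $H=\langle F\rangle$ is virtually solvable.

Such a group has a reducible subgroup of index at most some $I_d$ depending only on $d$. To see this, let $G^0$ be the identity component of the Zariski closure of $H$. By the Lie–Kolchin theorem, $G^0$ has between $1$ and $d$ nonzero weight spaces, and $H$ permutes them. If one of them is a proper subspace, its stabilizer has index at most $d$. Otherwise $G^0$ is a connected group of scalars in $\mathrm{SL}_d$, hence trivial. Then $H$ is finite, and Jordan's theorem gives an abelian subgroup of bounded index.

Take $q=DI_d$. Then $D$ elements of $E$ lie in one coset of a reducible group. They are linearly dependent, a contradiction.

*Characteristic $p$.* Everything is defined over a finitely generated field $K_0$. Write $K_0$ as the function field of a normal projective variety over $\mathbb F_p$. The prime divisors give non-archimedean absolute values that satisfy a product formula with positive weights [BG, §1.4]. The elements with $|x|_v\le1$ for all $v$ form a finite field $\mathbb F$. If $K_0$ is finite, the family of absolute values is empty and $\mathbb F=K_0$.

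Summing Proposition 3.1 over $v$ now gives $\Lambda_v=0$ for every $v$. So for every $\epsilon>0$ there is a norm at $v$ in which all elements of $T^{-1}T$ have operator norm at most $e^\epsilon$. It follows that all eigenvalues of elements of $H=\langle T^{-1}T\rangle$ have absolute value at most $1$ at $v$. Thus all traces of elements of $H$ lie in $\mathbb F$.

The group $H$ contains a basis $h_1,\dots,h_D$ of the matrix algebra, and the map $h\mapsto(\operatorname{tr}hh_i)_i$ is injective. So $H$ is finite. Since $T$ lies in a coset of $H$, this contradicts the hypothesis. ∎

Call a subgroup of $\mathrm{GL}_d(K)$ *special* if it is the stabilizer of a proper nonzero subspace, or if $\operatorname{char}K>0$ and it has the form $K^\times H$ with $H$ locally finite. This class is closed under conjugation. Let $\gamma(\mu)$ be the supremum of the $\mu$-masses of cosets of special subgroups.

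**Theorem 4.2.** *Every probability measure $\mu$ on $\mathrm{GL}_d(K)$, $d\ge2$, satisfies $\|\pi(\mu)\|\le C\gamma(\mu)^c$.*

*Proof.* Rescaling matrices changes neither side, so assume that $\mu$ is supported on $\mathrm{SL}_d(K)$. Put $\gamma=\gamma(\mu)$ and $\sigma=\check\mu*\mu$, where $\check\mu(g)=\mu(g^{-1})$. Every positive convolution power of $\sigma$ is an average of translates of $\mu$. So it gives mass at most $\gamma$ to each special coset.

We first bound the mass of linear subspaces, by a standard induction on dimension. For $0\le r<D$, let $a_r=\sup\sigma^{*r}(U)$ over linear spaces $U$ of matrices with $\dim U\le r$. Then $a_0=0$.

Let $r\ge1$ and $\sigma^{*r}(U)>0$. Since $U$ contains an invertible matrix, the algebra $\{a:aU\subset U\}$ has dimension at most $r<D$. By Burnside's theorem it preserves a proper nonzero subspace of $K^d$. So for independent $g,g'$ of law $\sigma$, the equality $g^{-1}U=g'^{-1}U$ has probability at most $\gamma$. By Cauchy–Schwarz,
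$$\sigma^{*r}(U)^2\le\mathbb E_{g,g'}\,\sigma^{*(r-1)}(g^{-1}U\cap g'^{-1}U)\le\gamma+a_{r-1}.$$
Inductively $a_r\le2\gamma^{2^{-r}}$. Thus $\mu_1=\sigma^{*(D-1)}$ gives mass at most $2\gamma^{2^{-D}}$ to every proper linear subspace.

Sample $s\ge D+1$ independent elements from $\mu_1$. The probability that some $D$ of them are linearly dependent is at most $2Ds^D\gamma^{2^{-D}}$. This event includes all repetitions.

In characteristic $p$ we must also exclude cosets of finite groups. Let $g_1,\dots,g_D$ be linearly independent, put $h_i=g_1^{-1}g_i$, and let $\mathcal A$ be the $\overline{\mathbb F}_p$-span of the $h_i$. Suppose a finite group $H$ contains all the $h_i$. The coordinates of $h\in H$ in this basis solve the nonsingular system
$$\operatorname{tr}(hh_j)=\sum_i c_i\operatorname{tr}(h_ih_j),$$
whose coefficients lie in $\overline{\mathbb F}_p$. So $H\subset\mathcal A$. It follows that $\mathcal A$ is a finite-dimensional $\overline{\mathbb F}_p$-algebra, and that $H$ lies in the locally finite group $\mathcal A^\times$. This group depends only on $g_1,\dots,g_D$. Hence, given $g_1,\dots,g_D$, a further sample lies with them in a coset of a finite group with probability at most $\gamma$.

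The sample therefore satisfies the hypotheses of Theorem 4.1, except with probability at most $Cs^{D+1}\gamma^{2^{-D}}$. Since $\mu_1$ is the mean of the empirical measure of the sample,
$$\|\pi(\mu)\|^{2(D-1)}=\|\pi(\mu_1)\|\le Cs^{-\theta}+Cs^{D+1}\gamma^{2^{-D}}.$$
Take $s=D+\lceil\gamma^{-2^{-D}/(D+2)}\rceil$. ∎

## 5. Proofs of Theorems A and C

### Removing the multiplicative constant

For Theorems A and B it suffices to prove
$$\|\lambda(\mu)\|\le C\beta(\mu)^c. \tag{10}$$
Indeed, (10) gives the one percent property. By [BJ, Proposition 6], the one percent property with modulus $\delta$ implies
$$\|\lambda(\mu)\|\le1-c'(1-\beta(\mu)),\qquad c'=\delta(1/2)^4/2000.$$
Assume $C\geq 1$ and put $\beta_0=C^{-2/c}$. If $\beta\le\beta_0$, then $C\beta^c\le\beta^{c/2}$. If $\beta\ge\beta_0$, then $1-c'(1-\beta)\le\beta^{c'\beta_0}$.

The same reduction applies to Theorem C, using the bound of [BB, Corollary 1.2] quoted in the introduction.

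### Proof of Theorem A

Enlarging the ambient group changes neither $\|\lambda(\mu)\|$ nor $\beta(\mu)$. So assume that $K$ is algebraically closed and $\Gamma=\mathrm{GL}_d(K)$.

Put $\varepsilon=\|\lambda(\mu)\|/3$, and choose nonnegative unit vectors $\xi,\zeta$ with $\langle\lambda(\mu)\xi,\zeta\rangle\ge2\varepsilon$. As in [BJ], consider
$$\Omega=\{g:\langle\lambda(g)\xi,\zeta\rangle\ge\varepsilon\}.$$
Then $\mu(\Omega)\ge\varepsilon$. Every probability measure $\sigma$ supported on a left translate of $\Omega$ has $\|\lambda(\sigma)\|\ge\varepsilon$.

We maintain a set $E\subset\Omega$ of positive mass and a partial flag in $K^d$ preserved by $H_E=\langle E^{-1}E\rangle$. We start with $E=\Omega$ and the trivial flag.

Suppose that $H_E$ has non-amenable image on some graded piece $V$ of the flag. Then $\dim V\ge2$. Fix $g_0\in E$, and let $\sigma$ be the normalized restriction of $\mu$ to $E$, translated by $g_0^{-1}$. It is a probability measure on $H_E$. By (1), $\|\pi_{\mathbb P(V)}(\sigma)\|\ge\varepsilon$. Theorem 4.2 gives $E'\subset E$ such that
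$$\mu(E')\ge c\,\varepsilon^C\mu(E)$$
and the image of $H_{E'}$ in $\mathrm{GL}(V)$ lies in a special subgroup.

Replace $E$ by $E'$. Either we can now refine the flag inside $V$, or the image on $V$ has become amenable and stays so. The process therefore stops after at most $2d$ steps.

At the end, $H_E$ has amenable image on every graded piece. The kernel of its action on the sum of the pieces is unipotent. So $H_E$ is amenable. Since $E$ lies in one coset of $H_E$, we get $\beta(\mu)\ge\varepsilon(c\,\varepsilon^C)^{2d}$. This is (10). ∎

**Remark.** In characteristic zero, all special subgroups are stabilizers of subspaces, so the process can be continued until the flag is complete. Thus on $\mathrm{GL}_d(\mathbb C)$,
$$\|\lambda(\mu)\|\le C\sup_{\mathcal F,\mathcal F'}\mu\{g:g\mathcal F=\mathcal F'\}^{c},$$
where $\mathcal F,\mathcal F'$ range over complete flags.

### Proof of Theorem C

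The lower bound follows from $\mu(gH)=\langle\pi_{G/H}(\mu)\delta_H,\delta_{gH}\rangle$.

Let $H$ be a proper algebraic subgroup, with Lie algebra $\mathfrak h\ne\mathfrak g$ of dimension $r$. We claim that $H^0$ fixes a line in an irreducible $G$-module $V$ with $2\le\dim V\le2^{\dim G}$.

- If $\mathfrak h$ is an ideal, take for $V$ a simple ideal not contained in $\mathfrak h$. Then $H^0$ acts trivially on $V$.
- Otherwise the line $\bigwedge^r\mathfrak h\subset\bigwedge^r\mathfrak g$ is $H$-stable but not $G$-stable. So it has nonzero projection to some nontrivial irreducible summand $V$.

The representation $\pi_{G/H}$ embeds in $\pi_{G/H^0}$. By (1) and Theorem 4.2,
$$\|\pi_{G/H}(\mu)\|\le\|\pi_{\mathbb P(V)}(\mu)\|\le C\beta_{\rm alg}(\mu)^c.$$
In the last step we used that the stabilizer in $G$ of a proper nonzero subspace of $V$ is a proper algebraic subgroup. ∎

## 6. Hyperbolic groups

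Fix a $\delta$-hyperbolic Cayley graph of $\Gamma$, with distance $|x-y|$ and Gromov product $(x|y)_o$. In this section, constants depend only on this graph. Finite groups count as virtually cyclic. We use the Morse lemma and the following known facts; see [BH] for background.

**(H1)** If $p$ is a nearest point to $a$ in an $O(\delta)$-quasiconvex set containing $x$, then $[a,x]$ is within bounded Hausdorff distance of $[a,p]\cup[p,x]$.

**(H2)** An element $a$ of infinite order fixes exactly two boundary points. The stabilizer $E(a)$ of this pair is virtually cyclic.

**(H3)** (Paulin's lemma [Pa].) There is a constant $C_3$ with the following property. If two isometries move both endpoints of a geodesic segment of length at least $C_3(u+1)$ by at most $u$, then their commutator moves its midpoint by at most $C_3$. The reason is that both act on the middle part of the segment as translations, up to an error $O(\delta)$.

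**(H4)** (Breuillard–Fujiwara [BF, Theorem 1.4].) For every finite set $F$ of isometries, some element of $F\cup F^2$ has stable translation length at least $\inf_x\max_{f\in F}|x-fx|-C$.

Let $\mathcal B$ be the invariant class of half-spaces $\{x\in\Gamma:|x-a|<|x-b|\}$, where $a,b\in\Gamma$.

**Lemma 6.1.** *The class $\mathcal B$ has finite complexity.*

*Proof.* Fix $x_1,\dots,x_m\in\Gamma$ and geodesics $[x_i,x_j]$ between them. The union of these geodesics is $O(\delta)$-quasiconvex. Let $p_{ijl}$ be a nearest point to $x_l$ on $[x_i,x_j]$.

Given $a\in\Gamma$, let $p\in[x_i,x_j]$ be a nearest point to $a$ in the union. Among the points $p_{ijl}$, $1\le l\le m$, let $p^-$ and $p^+$ be the closest to $p$ on each side, allowing equality with $p$. For each $l$, the subsegment $[p,p_{ijl}]$ contains $p^-$ or $p^+$.

By two applications of (H1), the geodesic $[a,x_l]$ passes within bounded distance of every point of $[p,p_{ijl}]$. So it meets the set $Z$ of vertices within distance $C$ of $\{p^-,p^+\}$. Consequently
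$$|a-x_l|=\min_{z\in Z}\big(|a-z|+|z-x_l|\big)\qquad(1\le l\le m).$$
The set $Z$ has bounded size, and there are at most $m^4$ possibilities for it.

Choose $Z'$ in the same way for $b$. Given $Z$ and $Z'$, the trace of the half-space is determined by the signs of at most $Cm$ affine functions of the boundedly many numbers $|a-z|$ and $|b-z'|$. ∎

The next lemma is a form of the familiar uniform ping-pong in hyperbolic groups; compare [BF]. We prove the version we need.

**Lemma 6.2.** *There is $r=r(\Gamma)$ with the following property. Let $F\ni1$ be a finite symmetric set generating a subgroup that is not virtually cyclic. Then there are $o\in\Gamma$ and $h_1,h_2\in F^r$ such that the four sets*
$$U_h=\{x:|x-ho|\le|x-o|\},\qquad h=h_1^{\pm1},h_2^{\pm1},$$
*are pairwise disjoint.*

*Proof.* Choose a vertex $o$ minimizing $L=\max_{f\in F}|o-fo|$. Then $|F|$ is at most the size of a ball of radius $L$. Since $|F^j|\ge j$, we may replace $F$ by a bounded power and assume that $L$ exceeds any prescribed constant.

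By (H4), some $a\in F^2$ has stable translation length at least $L/2$. By (H2), there is $f\in F\setminus E(a)$. Put $b=faf^{-1}$. The fixed pair of $b$ differs from that of $a$, so $b$ commutes with no nonzero power of $a$.

For $z\in\{a^{\pm1},b^{\pm1}\}$ and $m\ge1$ we have $mL/2\le|o-z^mo|\le4mL$. Apply the Morse lemma to the orbit of $z$, in the metric divided by $L$. It shows that $(z^mo|z^{-m}o)_o\le CL$, and that $z$ moves every point of $[o,z^mo]$ by at most $CL$.

We claim that there is a constant $R$ such that $(a^{\pm m}o|b^{\pm m}o)_o\le RL$ for all $m$ and all choices of signs. If this fails for a given $R$, the two geodesics fellow-travel for length $RL$. Then $a$ and $b$ move both endpoints of a segment of length $RL$ by at most $CL$.

Let $q$ exceed the size of a ball of radius $C_3+1$. If $R$ is large in terms of $q$, then (H3) shows that the commutators $[a^i,b]$, $1\le i\le q$, all move the midpoint by at most $C_3$. Two of them must coincide. So $b$ commutes with a nonzero power of $a$, a contradiction. This proves the claim.

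Take $h_1=a^m$ and $h_2=b^m$. If $x\in U_h$, then $(x|ho)_o\ge|o-ho|/2\ge mL/4$. A common point of $U_h$ and $U_{h'}$ would therefore give $(ho|h'o)_o\ge mL/4-C$. This is impossible when $m$ is a large enough constant. ∎

### Proof of Theorem B

Both $\|\lambda(\mu)\|$ and $\beta(\mu)$ are $1$-Lipschitz in the $\ell^1$-norm. So it suffices to prove (10) for $\mu=u_S$, where $S$ is a family.

Let $r$ be as in Lemma 6.2. Take $\theta$ from Lemma 2.3 for the class $\mathcal B$ and $\omega=1/(16r)$. Let $0<\varepsilon<\|\lambda(\mu)\|$. Lemma 2.1 gives a subfamily $T$ that is $\theta$-regular on $\Gamma$, with $|T|\ge\varepsilon^{1/\theta}|S|$. By Lemma 2.3(b), the subfamily
$$T_0=\{g\in T:\operatorname{disc}(g\nu,\nu')\le1/(8r)\}$$
contains at least half of $T$. Put $F=T_0^{-1}T_0$. Every $h\in F^r$ satisfies $\operatorname{disc}(h\nu,\nu)\le1/4$.

Suppose that $\langle F\rangle$ is not virtually cyclic, and apply Lemma 6.2. Each $U_h$ is the complement of a member of $\mathcal B$, and $h^{-1}U_h\cup U_{h^{-1}}=\Gamma$. Hence
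$$\nu(U_h)+\nu(U_{h^{-1}})\ge3/4\qquad(h=h_1,h_2).$$
This is impossible, because the four sets are disjoint and $\nu$ is a probability measure.

So $T_0$ lies in a coset of a virtually cyclic group, and $\beta(\mu)\ge\varepsilon^{1/\theta}/2$. Thus $\|\lambda(\mu)\|\le(2\beta(\mu))^\theta$, which is (10). ∎
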